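\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title[Vilenkin--Fourier series near $L^1$]{Almost everywhere convergence and divergence near $L^1$ for unbounded Vilenkin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vilenkin systems, Carleson--Hunt theorem, Antonov's theorem, divergent Fourier series}

\begin{abstract}
We show that the Vilenkin--Fourier series of a function from $L\log L\log\log\log L$ converges almost everywhere on every product of finite cyclic groups, whatever their orders are. This follows from an exponential good-$\lambda$ inequality for the maximal partial sum operator with absolute constants. In the opposite direction, on each such infinite product we construct an almost everywhere divergent Fourier series in $L(\log L)^\alpha$ for every $\alpha<3/4$.
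\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Carleson \cite{Car} and Hunt \cite{Hunt}, the Fourier series of a function $f\in L^q(\T)$, $q>1$, converges almost everywhere. Kolmogorov's example shows that this fails for $q=1$, and so one asks how close to $L^1$ the function may be. Sj\"olin \cite{Sj} proved convergence in $L\log L\log\log L$, Antonov \cite{Ant} in $L\log L\log\log\log L$, and the recent preprint \cite{OAI} reaches $L\log L$. On the other hand, Konyagin \cite{Kon} constructed divergent series in $L(\log L)^\alpha$ for all $\alpha<1/2$; see also \cite{Gab}.

We study the same question for arbitrary Vilenkin systems. Let $\{p_j\}_{j\ge0}$ be integers, $p_j\ge2$, and let
$$
G=\prod_{j=0}^\infty\Z_{p_j}
$$
carry its Haar probability measure. Put $e(y)=e^{2\pi iy}$, $m_0=1$ and $m_{j+1}=p_jm_j$. The generalized Rademacher functions are $r_j(x)=e(x_j/p_j)$, and the Vilenkin functions are
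$$
w_n=\prod_j r_j^{n_j},\qquad\text{where } n=\sum_j n_jm_j,\quad 0\le n_j<p_j.
$$
The system is called bounded if $\sup p_j<\infty$. When all $p_j$ equal $2$, it is the Walsh system. For $f\in L^1(G)$ we write
$$
S_nf=\sum_{k<n}\widehat f(k)w_k,\qquad S^*f=\sup_n|S_nf|.
$$
The letters $C$ and $c$, as well as the signs $\lesssim$ and $\asymp$, refer to positive absolute constants. In particular, these constants never depend on $\{p_j\}$.

Our main result is the following.

\begin{theorem}\label{thm_conv}
Let $\{p_j\}$ be arbitrary. If
$$
\int_G|f|\log(e+|f|)\log\log\log(100+|f|)<\infty,
$$
then $S_nf\to f$ almost everywhere.
\end{theorem}

We deduce it from a distributional inequality. A \emph{generalized interval} is a subset of $G$ obtained by fixing $x_0,\ldots,x_{j-1}$ and letting $x_j$ run over an arc of $\Z_{p_j}$ (the whole group counts as an arc). Let $\mathcal Mf(x)$ be the supremum of the averages of $|f|$ over the generalized intervals containing $x$.

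\begin{theorem}\label{thm_dist}
Suppose that $|f|\le1$, $0<\lambda\le1$ and $t\ge\log(e/\lambda)$. Then
$$
\big|\{\mathcal Mf\le\lambda,\ S^*f>Ct\lambda\}\big|\lesssim e^{-t}\|f\|_{L^2}^2 .
$$
\end{theorem}

In particular, Hunt's estimates hold in their original form on every group $G$: if $|f|\le1$, then
\begin{equation}\label{hunt}
|\{S^*f>y\}|\lesssim\|f\|_{L^1}\cdot
\begin{cases} y^{-1}\log(e/y),&0<y\le1,\\ e^{-cy},&y\ge1.\end{cases}
\end{equation}
By the Marcinkiewicz interpolation theorem, $S^*$ is therefore bounded on $L^q$, $1<q<\infty$, uniformly in $\{p_j\}$.

The last theorem limits the possible improvements of Theorem~\ref{thm_conv}, again for each Vilenkin system.

\begin{theorem}\label{thm_div}
Let $\{p_j\}$ be arbitrary, and let $\Psi\ge0$ be a nondecreasing function on $[0,\infty)$ such that $\Psi(y)=o\big((\log y/\log\log y)^{3/4}\big)$ as $y\to\infty$. Then there is a nonnegative $f\in L^1(G)$ with $\int f\,\Psi(f)<\infty$ and $S^*f=\infty$ almost everywhere.
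\end{theorem}

For the Walsh system, almost everywhere convergence in $L^q$ is due to Billard \cite{Bil} and Sj\"olin \cite{Sj}, and Theorem~\ref{thm_conv} is due to Sj\"olin and Soria \cite{SS}. Gosselin \cite{Gos} proved the $L^q$ theorem for bounded Vilenkin systems. The closest predecessor of Theorem~\ref{thm_div} is Bochkarev's work \cite{Boch} on the Walsh system and multiplicative systems, where the exponent is $1/2$ instead of $3/4$.

Several norm inequalities are known without any assumption on $\{p_j\}$. These include Young's theorem on the uniform boundedness of the operators $S_n$ \cite{Young1} and Tselishchev's version of the Rubio de Francia inequality \cite{Tsel}. The published pointwise results are much weaker. G\'at \cite{Gat}, who describes the convergence problem as a central one for unbounded groups, proved convergence for $L^2$ functions whose coefficients satisfy an additional decay condition.

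Let us comment on the results and the methods. First, Theorems \ref{thm_conv} and \ref{thm_div} place the critical power of the logarithm in $[3/4,1]$ for every Vilenkin system. We do not determine its value. Nor do we reach the class $L\log L$, which is now known on the circle.

Next, as in \cite{Young1} and \cite{Tsel}, the proof has a martingale part, which links different coordinates, and a singular integral part on one cyclic group. For the second part we need more than the usual statement of the Carleson--Hunt theorem, because the estimate will be summed over a number of frequencies that is polynomial in $1/\lambda$. So we prove the case of one cyclic group directly; Carleson's theorem is not used anywhere.

Many ingredients are borrowed. Tiles and their ordering come from \cite{Fef}, \cite{LT} and \cite{Thiele}. The plan of selecting single tiles and then estimating pointwise outside exponentially small sets is known in the Walsh case, and is carried out on the line in \cite{DP}. Theorem~\ref{thm_dist} is modelled on Hunt's inequality for the conjugate function \cite{Hunt2}. The use of two modulations on each cyclic group is Young's idea \cite{Young1}, and the summation over doubly exponential heights is Antonov's. Theorem~\ref{thm_div} follows the tradition of \cite{Kon} and \cite{Boch}, where the high frequencies of a product allow each point to choose its own test function.

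\section{Preliminaries}

\subsection{Martingales, tiles and blocks}

Let $\F_j$ be the $\sigma$-algebra generated by $x_0,\ldots,x_{j-1}$, and let $I_j(x)$ be its atom containing $x$. We put $\E_j=\E(\cdot\,|\F_j)$ and $\Delta_j=\E_{j+1}-\E_j$. If $\omega$ is a multiple of $m_j$, then $w_{\omega+k}=w_\omega w_k$ for $k<m_j$. Since $S_{m_j}=\E_j$, we get
\begin{equation}\label{shift}
(S_{\omega+k}-S_\omega)f=w_\omega\, S_k\E_j(f\bar w_\omega),\qquad 0\le k\le m_j .
\end{equation}
For an integer $n\ge0$ we write $n^{(j)}=\sum_{k\ge j}n_km_k$.

A \emph{tile} of level $j$ is a pair $P=(I,\omega)$, where $I=I_P$ is an atom of $\F_j$ and $\omega\ge0$ is a multiple of $m_j$. For a given function $f$, its coefficient is
$$
z_P=\frac1{|I|}\int_If\bar w_\omega .
$$
Put $P_j(x,n)=(I_j(x),n^{(j)})$. If $P=(I,\xi)$ has level $k$, we say that the tiles $P_j(x,\xi)$ with $x\in I$ and $j\ge k$ lie \emph{below} $P$. This is a partial order.

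The functions $\one_Iw_\omega$ that correspond to incomparable tiles are orthogonal. Indeed, either the two atoms are disjoint, or the two frequencies differ in a digit whose coordinate is not fixed on the smaller atom.

A \emph{block} of level $j$ is a pair $B=(I,\omega)$, where $I=I_B$ is an atom of $\F_j$ and $\omega\ge0$ is a multiple of $m_{j+1}$. It has $p_j$ \emph{upper tiles} $(I,\omega+lm_j)$, $0\le l<p_j$, and $p_j$ \emph{lower tiles}
$$
B(u)=(I\cap\{x_j=u\},\omega),\qquad u\in\Z_{p_j}.
$$
Each lower tile lies below each upper tile. Conversely, if a lower tile lies strictly below a tile $P$, then one of the upper tiles lies below $P$. Every tile of positive level is a lower tile of exactly one block. We write $B_j(x,n)=(I_j(x),n^{(j+1)})$. Thus $P_j(x,n)$ is an upper tile and $P_{j+1}(x,n)$ is a lower tile of this block.

On $\Z_p$ we use the normalized counting measure and the notation
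$$
e_l(u)=e(lu/p),\qquad s_\beta h=\sum_{0\le l<\beta}\widehat h(l)e_l,\qquad s^*h=\max_{0\le\beta<p}|s_\beta h| .
$$
To a block $B$ we attach the function $h_B(u)=z_{B(u)}$ on $\Z_{p_j}$. Its Fourier coefficients are the coefficients of the upper tiles of $B$. Splitting $[0,n)$ into the intervals $[n^{(j+1)},n^{(j)})$ and using \eqref{shift}, we obtain the finite sum
\begin{equation}\label{levels}
S_nf(x)=\sum_{j\ge0}T_j(x,n),\qquad T_j(x,n)=w_{n^{(j+1)}}(x)\,\big(s_{n_j}h_{B_j(x,n)}\big)(x_j).
\end{equation}
Note that $T_j(x,n)$ depends on $n$ only through $n^{(j)}$.

\subsection{Operators on one cyclic group}

We denote by $M$ the uncentered maximal operator over the arcs of $\Z_p$ or over the intervals of $\Z$. Both $M$ and $\mathcal M$ are of weak type $(1,1)$ with absolute constants. For $\mathcal M$ the usual Vitali argument applies, since two generalized intervals with different $j$ are either nested or disjoint.

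For $u\in\Z_p\setminus\{0\}$ put $\kappa(u)=(1-e(u/p))^{-1}$, and let
$$
Kh(u)=\frac1p\sum_{v\ne u}\kappa(u-v)h(v).
$$
Summing a geometric progression, we get
\begin{equation}\label{dirichlet}
s_\beta h=\frac\beta p\,h+Kh-e_\beta K(\bar e_\beta h).
\end{equation}
If the residues are represented by integers from $(-p/2,p/2]$, then
\begin{equation}\label{kernel}
\frac{\kappa(u)}p=\frac{i}{2\pi u}+O\Big(\frac1p\Big),\qquad
\frac{|\kappa(u)-\kappa(v)|}p\lesssim\frac{\dist(u,v)}{|u|\,|v|},
\end{equation}
where $\dist$ is the cyclic distance.

We use two classical facts. The first is that the maximal truncated Hilbert transform on $\ell^q(\Z)$ has norm $O(q)$ for $q\ge2$. By \eqref{kernel}, the same bound holds for $K$ on $L^q(\Z_p)$.

The second concerns the Marcinkiewicz function. Let $\{J\}$ be disjoint arcs or intervals, let $|J|$ be the number of points in $J$, and let $\ell_J\ge|J|$. Then
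\begin{equation}\label{marc}
\Lambda(u)=\sum_J\frac{|J|\,\ell_J}{(\ell_J+\dist(u,J))^2}
\quad\text{satisfies}\quad
\|\Lambda\|_q\lesssim q\,\|\one_{\bigcup J}\|_q,\quad 1\le q<\infty .
\end{equation}
Indeed, $\sum_u\Lambda(u)g(u)\lesssim\sum_J|J|\min_JMg$ for $g\ge0$, and the norm of $M$ on $L^{q'}$ is $O(q)$.

\subsection{Scheme of proof}

We reduce Theorem~\ref{thm_dist} to two lemmas. The first deals with one frequency and all coordinates, and is proved in Section~\ref{sec_tree}. The second deals with one coordinate and all frequencies, and is proved in Section~\ref{sec_cyclic}.

\begin{lemma}\label{lem_tree}
Let $f$ be a bounded function, let $(I_0,\xi)$ be a tile of level $k$, and let $\lambda>0$, $t\ge1$. For $x\in I_0$ let $\tau(x)$ be the least $j\ge k$ such that $Mh_{B_j(x,\xi)}(x_j)>\lambda$, with $\tau(x)=\infty$ if there is none. Then
$$
\Big|\Big\{x\in I_0:\ \sup_{k\le l<\tau(x)}\Big|\sum_{j=k}^lT_j(x,\xi)\Big|>Ct\lambda\Big\}\Big|\lesssim e^{-t}|I_0| .
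$$
\end{lemma}

\begin{lemma}\label{lem_cyclic}
Let $h$ be a function on $\Z_p$ with $|h|\le1$, and let $0<\lambda\le1$, $t\ge\log(e/\lambda)$. Then the normalized measure of the set $\{Mh\le\lambda,\ s^*h>Ct\lambda\}$ is at most $Ce^{-t}\|h\|_2^2$.
\end{lemma}

Given $\lambda$ and $t$ as in Theorem~\ref{thm_dist}, we use the following parameters both here and in Section~\ref{sec_cyclic}:
\begin{equation}\label{param}
t_\nu=t+\nu,\quad \eps_\nu=e^{-t_\nu}\quad(\nu\ge0);\qquad \lambda_0=\lambda,\quad\lambda_\nu=2\eps_{\nu-1}\quad(\nu\ge1).
\end{equation}
Since $e^{1-t}\le\lambda\le1$, they satisfy
\begin{equation}\label{param2}
\eps_\nu\le\lambda_\nu\le1,\qquad t_\nu\ge\log(e/\lambda_\nu),\qquad\sum_\nu t_\nu\lambda_\nu\lesssim t\lambda,\qquad\sum_\nu\eps_\nu^2\lesssim e^{-t}.
\end{equation}

\subsection{Combinatorial construction: the ranks of tiles}

Fix $f$ with $|f|\le1$. Let $\mathcal A_\nu$ be the set of maximal tiles among those with $|z_P|>\eps_\nu$. These tiles are pairwise incomparable, so Bessel's inequality gives $\sum_{P\in\mathcal A_\nu}|I_P|\le\eps_\nu^{-2}\|f\|_2^2$.

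A block may be very long, and we also have to single out the tiles that are close to $\mathcal A_\nu$ inside their block. Put $A_\nu(B)=\{u:B(u)\in\mathcal A_\nu\}$. Let $\mathcal A_\nu'$ be the union of $\mathcal A_\nu$ and the set of all tiles $B(u)$ such that $M\one_{A_\nu(B)}(u)>\eps_\nu$. Finally, let $\mathcal T_\nu=\mathcal A'_0\cup\ldots\cup\mathcal A'_\nu$. The weak type of $M$ yields
\begin{equation}\label{packing}
\sum_{P\in\mathcal T_\nu}|I_P|\lesssim\eps_\nu^{-3}\|f\|_2^2 .
\end{equation}

The \emph{rank} $\rk P$ is the least $\nu$ such that $P$ lies below a tile of $\mathcal T_\nu$; it is infinite if there is no such $\nu$. The rank does not increase when we pass to a tile lying below $P$. The main property of this construction is that
\begin{equation}\label{small}
\rk B(u)\ge\nu\ge1\quad\Longrightarrow\quad Mh_B(u)\le\lambda_\nu .
\end{equation}
Indeed, in this case no upper tile of $B$ lies below a tile of $\mathcal A_{\nu-1}$. Hence every lower tile of $B$ whose coefficient exceeds $\eps_{\nu-1}$ in modulus belongs to $\mathcal A_{\nu-1}$ itself. So $|h_B|\le\eps_{\nu-1}+\one_{A_{\nu-1}(B)}$, and \eqref{small} follows because $B(u)\notin\mathcal A'_{\nu-1}$.

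Now let $B$ be a block with $h_B\ne0$. Some upper tile of $B$ has a nonzero coefficient, and therefore a finite rank. Denote by $\rk B$ the least rank of an upper tile of $B$, and choose an index $l_B$ of an upper tile with this rank. For $0\le\nu\le\rk B$ put
$$
d_B=h_B-\widehat h_B(l_B)e_{l_B},\qquad g_{B,\nu}=d_B\one_{\{u:\,\rk B(u)\le\nu\}},\qquad g'_{B,\nu}=d_B\one_{\{u:\,\rk B(u)=\nu\}} .
$$
These functions are bounded by $2$. We claim that
\begin{equation}\label{energy}
\sum_{B:\,\rk B\ge\nu}|I_B|\,\|g_{B,\nu}\|_2^2\le5\sum_{P\in\mathcal T_\nu}|I_P| .
\end{equation}

If $\rk B>\nu$, then each lower tile of $B$ of rank at most $\nu$ belongs to $\mathcal T_\nu$. So such blocks contribute at most $4\sum_{\mathcal T_\nu}|I_P|$.

If $\rk B=\nu$, we assign to $B$ a tile $(I_0,\xi)\in\mathcal T_\nu$ below which the chosen upper tile lies. If $j$ is the level of $B$, then $|d_B(x_j)|=|\Delta_j(f\bar w_\xi)(x)|$ for $x\in I_B$. Different blocks assigned to the same tile have different atoms $I_B$. By the orthogonality of martingale differences, they contribute at most $\int_{I_0}|f|^2\le|I_0|$ together. This proves \eqref{energy}.

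\subsection{The proof of Theorem~\ref{thm_dist}}

For each $\nu\ge0$ we remove from $G$ the following sets.

\begin{itemize}
\item[(a)] For each tile of $\mathcal T_\nu$, the exceptional set of Lemma~\ref{lem_tree} with the parameters $\lambda_\nu$ and $5t_\nu$.
\item[(b)] For each block $B$, say of level $j$, with $h_B\ne0$ and $\rk B\ge\nu$, and for each $g\in\{g_{B,\nu},g'_{B,\nu}\}$, the set of $x\in I_B$ such that $x_j$ lies in the exceptional set of Lemma~\ref{lem_cyclic} for the function $g/2$ and the parameters $\lambda_\nu$ and $5t_\nu$.
\end{itemize}

By \eqref{packing}, \eqref{energy} and \eqref{param2}, the total measure removed is at most
$$
C\sum_\nu\eps_\nu^5\eps_\nu^{-3}\|f\|_2^2\lesssim e^{-t}\|f\|_2^2 .
$$

Fix a remaining point $x$ with $\mathcal Mf(x)\le\lambda$, and fix $n$. We have to show that $|S_nf(x)|\lesssim t\lambda$. For any block $B$ of level $j$ with $x\in I_B$ we have $Mh_B(x_j)\le\mathcal Mf(x)\le\lambda_0$. So at the point $u=x_j$ the implication \eqref{small} is also valid for $\nu=0$.

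The numbers $\rho_j=\rk P_j(x,n)$ form a nonincreasing sequence. If $\rho_{j+1}=\infty$, then $h_{B_j(x,n)}=0$ by \eqref{small}, and so $T_j(x,n)=0$. The other terms of \eqref{levels} fall into two groups.

\subsubsection{Case 1: $\rho_j=\rho_{j+1}=\nu$}
For a fixed finite $\nu$ these indices are consecutive. Let $[j_1,j_2]$ be any finite interval of them. Choose a tile $(I_0,\xi)\in\mathcal T_\nu$, of level $k\le j_1$, below which $P_{j_1}(x,n)$ lies. Then $\xi^{(j)}=n^{(j)}$ and $T_j(x,n)=T_j(x,\xi)$ for $j\ge j_1$.

For $k\le j\le j_2$ we have $\rk P_{j+1}(x,\xi)\ge\rk P_{j_2+1}(x,\xi)=\nu$. By \eqref{small}, the stopping time of Lemma~\ref{lem_tree} with the parameter $\lambda_\nu$ satisfies $\tau(x)>j_2$. Since $x$ avoids the sets (a), subtracting two sums that start at $k$ gives
$$
\Big|\sum_{j=j_1}^{j_2}T_j(x,n)\Big|\lesssim t_\nu\lambda_\nu .
$$

\subsubsection{Case 2: $\rho_j>\rho_{j+1}$}
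Put $B=B_j(x,n)$ and $\mu=\rho_{j+1}$. We may assume that $h_B\ne0$. Then $\mu\le\rk B\le\rho_j$. All lower tiles of $B$ have rank at most $\rk B$, so
$$
h_B=\widehat h_B(l_B)e_{l_B}+g_{B,\mu}+\sum_{\mu<\nu\le\rk B}g'_{B,\nu}.
$$
Note that $|\widehat h_B(l_B)|\le Mh_B(u)$ for every $u$. Applying \eqref{small} at $u=x_j$, we get $|\widehat h_B(l_B)|\le\lambda_\mu$ and $Mg_{B,\mu}(x_j)\le2\lambda_\mu$. Applying it on the support of $g'_{B,\nu}$, we get $|g'_{B,\nu}|\le2\lambda_\nu$ everywhere. Since $x$ avoids the sets (b),
$$
|T_j(x,n)|\le s^*h_B(x_j)\lesssim\sum_{\rho_{j+1}\le\nu\le\rho_j}t_\nu\lambda_\nu .
$$
A given $\nu$ appears on the right for at most two indices $j$ with $\rho_j>\rho_{j+1}$.

Adding up the two cases, we obtain $|S_nf(x)|\lesssim\sum_\nu t_\nu\lambda_\nu\lesssim t\lambda$. This proves Theorem~\ref{thm_dist}, given the two lemmas.

\subsection{The proof of Theorem~\ref{thm_conv}}

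We first check \eqref{hunt}. Let $|f|\le1$. Theorem~\ref{thm_dist} with $t=\log(e/\lambda)$ and the weak type of $\mathcal M$ give
$$
|\{S^*f>C\lambda\log(e/\lambda)\}|\lesssim\lambda^{-1}\|f\|_1,\qquad0<\lambda\le1 .
$$
Solving $y=C\lambda\log(e/\lambda)$ for $\lambda$, we get \eqref{hunt} for $y\le C$. For $y\ge C$ we take $\lambda=1$ and $t=y/C$. By interpolation, $S^*$ is bounded on $L^2$. Vilenkin polynomials are dense in $L^2$, so $S_nf\to f$ almost everywhere for every bounded $f$.

Now let $f$ be as in Theorem~\ref{thm_conv}. Put $N_k=\exp(2^k)$,
$$
f_0=f\one_{\{|f|\le N_0\}},\qquad f_k=f\one_{\{N_{k-1}<|f|\le N_k\}},\qquad a_k=2^k\|f_k\|_1\quad(k\ge1).
$$
The assumption implies that $\sum_{k\ge1}a_k\log(k+1)<\infty$. Applying \eqref{hunt} to $f_k/N_k$, we see that
$$
|\{S^*f_k>y\}|\lesssim a_k/y\qquad\text{for all }y\ge k^{-2}.
$$
Therefore
$$
\sum_{k\ge1}|\{S^*f_k>1\}|<\infty,\qquad
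\sum_{k\ge1}\int_{\{k^{-2}<S^*f_k\le1\}}S^*f_k\lesssim\sum_{k\ge1}a_k\log(k+1)<\infty .
$$
Together with the Borel--Cantelli lemma, this shows that $\sum_kS^*f_k<\infty$ almost everywhere. The function $f_0+\ldots+f_l$ is bounded, so almost everywhere
$$
\limsup_{n\to\infty}|S_nf-f|\le\sum_{k>l}\big(S^*f_k+|f_k|\big).
$$
It remains to let $l\to\infty$.

\section{The proof of Lemma~\ref{lem_tree}}\label{sec_tree}

\subsection{Reduction to martingale differences}

We work on $I_0$ with the normalized measure. For $j\ge k$ put $z_j=\E_j(f\bar w_\xi)$ and $d_j=z_{j+1}-z_j$. On a fixed atom of $\F_j$ we regard $z_{j+1}$, $d=d_j$ and $h=h_{B_j(x,\xi)}$ as functions of $x_j\in\Z_p$, where $p=p_j$.

Let $\beta=\xi_j$. Then $h$ is a unimodular constant multiple of $e_\beta z_{j+1}$. Since $s_\beta e_\beta=0$, the formulas \eqref{levels} and \eqref{dirichlet} give
\begin{equation}\label{Qj}
\overline{w_\xi(x)}\,T_j(x,\xi)=\bar e_\beta s_\beta(e_\beta d)=\frac\beta p\,d+\bar e_\beta K(e_\beta d)-Kd .
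\end{equation}

The set $\{\tau\ge j\}$ is $\F_j$-measurable, and $\{\tau>j\}$ is $\F_{j+1}$-measurable. Define
$$
\pi_j=\E_j\one_{\{\tau=j\}},\qquad\sigma_j=\pi_j+\lambda^{-2}\E_j\big(|d_j|^2\one_{\{\tau>j\}}\big).
$$
We will construct $\F_{j+1}$-measurable functions $X_j$ that coincide with \eqref{Qj} on $\{\tau>j\}$ and satisfy
\begin{equation}\label{moments}
|\E_jX_j|\lesssim\lambda\sigma_j,\qquad\E_j|X_j|^q\le(Cq\lambda)^q\sigma_j\quad(q\ge2).
\end{equation}

\subsection{Calder\'on--Zygmund decomposition on one atom}

On the atoms of $\F_j$ that do not meet $\{\tau>j\}$ we put $X_j=0$. Fix any other atom. Then $\Omega=\{Mh>\lambda\}$ is a proper subset of $\Z_p$ of measure $\pi_j$, and its complement $\Omega^c$ corresponds to $\{\tau>j\}$.

Take a Whitney decomposition of $\Omega$ into arcs $J$ with $|J|\asymp\dist(J,\Omega^c)$. We have $|z_j|\le\|h\|_1\le\lambda$. Hence $|d|\le2\lambda$ on $\Omega^c$, and the average of $|d|$ over each $J$ is $O(\lambda)$. As $d$ has mean value zero, it follows that
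\begin{equation}\label{drift}
\big|\E_j\big(d_j\one_{\{\tau>j\}}\big)\big|\lesssim\lambda\pi_j .
\end{equation}

For $\gamma\in\{0,\beta\}$ write $e_\gamma d=g_\gamma+b_\gamma$, where $g_\gamma$ is obtained from $e_\gamma d$ by averaging it over each arc $J$. Then
$$
\|g_\gamma\|_\infty\lesssim\lambda,\qquad\|g_\gamma\|_2^2\lesssim\lambda^2\sigma_j,\qquad\|b_\gamma\|_1\lesssim\lambda\pi_j .
$$
The function $b_\gamma$ vanishes on $\Omega^c$ and has mean value zero on each $J$. By \eqref{kernel}, we have $|Kb_\gamma|\lesssim\lambda\Lambda$ on $\Omega^c$, where $\Lambda$ is the function \eqref{marc} with $\ell_J=|J|$. We put
$$
X_j=\frac\beta p\,d\,\one_{\Omega^c}+Y_\beta-Y_0,\qquad Y_\gamma=\bar e_\gamma\big(Kg_\gamma+\one_{\Omega^c}Kb_\gamma\big).
$$
This function equals \eqref{Qj} on $\Omega^c$. The second estimate in \eqref{moments} follows from $\|Kg_\gamma\|_q\lesssim q\|g_\gamma\|_q\lesssim q\lambda\sigma_j^{1/q}$ and from \eqref{marc}.

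To check the first one, note that $K$ is a convolution operator bounded on $L^2$. Therefore
$$
|\E_j(\bar e_\gamma Kg_\gamma)|\lesssim|\E_j(\bar e_\gamma g_\gamma)|=|\E_j(d-\bar e_\gamma b_\gamma)|\lesssim\lambda\pi_j .
$$
The mean values of the other terms are $O(\lambda\pi_j)$ by \eqref{drift} and by \eqref{marc} with $q=1$.

\subsection{Exponential estimates}

On $\{\tau>j\}$ both $|z_j|$ and $|z_{j+1}|$ are at most $\lambda$. We multiply the identity
$$
|d_j|^2=|z_{j+1}|^2-|z_j|^2-2\re(\bar z_jd_j)
$$
by $\one_{\{\tau>j\}}$ and sum over $l\le j\le l'$. The differences telescope to at most $\lambda^2$. The conditional expectation of the last term is controlled by \eqref{drift}, and $\E_l\sum_{j\ge l}\pi_j\le1$. Letting $l'\to\infty$, we get
$$
\E_l\sum_{j\ge l}\sigma_j\le C\qquad\text{for all }l\ge k .
$$
Put $\Sigma=\sum_{j\ge k}\sigma_j$. Each $\sigma_j$ is $\F_j$-measurable, so successive conditioning gives
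$$
\E\,\Sigma^q\le q!\,\E\sum_{j_1\le\ldots\le j_q}\sigma_{j_1}\cdots\sigma_{j_q}\le q!\,C^q,\qquad q=1,2,\ldots
$$
Thus $\Sigma\lesssim t$ outside a set of measure $O(e^{-t})$.

Let $\zeta\in\{\pm1,\pm i\}$. Expanding the exponential and using \eqref{moments}, we find that $\E_j\exp(c\lambda^{-1}\re\zeta X_j)\le1+\sigma_j$ if $c$ is small enough. Hence the functions
$$
\exp\Big(\sum_{j=k}^l\big(c\lambda^{-1}\re\zeta X_j-\sigma_j\big)\Big),\qquad l\ge k,
$$
form a positive supermartingale with expectation at most $1$. Its supremum exceeds $e^t$ on a set of measure at most $e^{-t}$.

Consequently, $\sup_l|\sum_{j=k}^lX_j|\lesssim t\lambda$ outside a set of measure $O(e^{-t})$. For $j<\tau(x)$ we have $T_j(x,\xi)=w_\xi(x)X_j(x)$, so the lemma is proved.

\section{The proof of Lemma~\ref{lem_cyclic}}\label{sec_cyclic}

\subsection{Reduction to an inequality on $\Z$}

Take an even smooth function $\phi\ge0$, supported in $\{1/2\le|v|\le2\}$, with $\sum_{s\in\Z}\phi(2^{-s}v)=1$ for $v\ne0$. Put $\psi_s(v)=\phi(2^{-s}v)/v$. Then $|\psi_s|\lesssim2^{-s}$ and $|\psi_s'|\lesssim2^{-2s}$. The operator
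$$
H^*g=\sup_{0\le a\le b}\Big|\sum_{s=a}^b\psi_s*g\Big|
$$
is dominated by the maximal truncated Hilbert transform and $M$. So its norm on $\ell^q(\Z)$ is $O(q)$ for $q\ge2$.

For a finitely supported function $h$ on $\Z$ and $\xi\in\R/\Z$ define
$$
A_s(x,\xi)=\sum_y\psi_s(x-y)\,e((x-y)\xi)\,h(y).
$$
We use the counting measure on $\Z$, and $\|\xi\|$ denotes the distance from $\xi$ to the nearest integer. We will prove that if $|h|\le1$, $0<\lambda\le1$ and $t\ge\log(e/\lambda)$, then for every $S\ge0$
\begin{equation}\label{onZ}
\Big|\Big\{x:\ Mh(x)\le\lambda,\ \sup_\xi\Big|\sum_{s=0}^SA_s(x,\xi)\Big|>Ct\lambda\Big\}\Big|\lesssim e^{-t}\|h\|_2^2 .
\end{equation}

Let us see why this is enough. For $p<4$ the lemma is trivial, since $s^*h\le3Mh$. For $p\ge4$ choose $S$ with $p/8<2^S\le p/4$. Extend $h$ periodically to $\Z$ and cut the extension off outside $[-p,2p)$. At a point $u\in[0,p)$, the maximal function of the resulting function is at most $\min(1,2Mh(u))$. By \eqref{dirichlet} and \eqref{kernel},
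$$
s^*h(u)\lesssim Mh(u)+\sup_\xi\Big|\sum_{s=0}^SA_s(u,\xi)\Big| .
$$
So the lemma follows from \eqref{onZ} with $\min(1,2\lambda)$ in place of $\lambda$.

\subsection{Selection of frequencies}

We again use the parameters \eqref{param}. Fix $\nu\ge0$ and put $R_\nu=\lceil\eps_\nu^{-5}\rceil$. A pair $(I,\xi)$, where $I$ is a dyadic interval in $\Z$, is called \emph{$\nu$-large} if
$$
\Big|\sum_{y\in I}h(y)e(-y\xi)\Big|>\eps_\nu|I| .
$$
Only finitely many intervals occur in such pairs. We go through them in order of nonincreasing length. For the current interval $I$ we select $\nu$-large pairs $(I,\xi)$ one after another, as long as this is possible under two rules:
\begin{itemize}
\item[(i)] fewer than $R_\nu$ of the previously selected pairs $(J,\eta)$ have $J\supset I$;
\item[(ii)] each of these pairs satisfies $\|\xi-\eta\|>R_\nu/|I|$.
\end{itemize}
Let $\mathcal S_\nu$ be the resulting family. Let $E_\nu$ be the set of points covered $R_\nu$ times by its intervals. By construction, for each $\nu$-large pair $(I,\xi)$ either $I\subset E_\nu$, or there is $(J,\eta)\in\mathcal S_\nu$ with $J\supset I$ and $\|\xi-\eta\|\le R_\nu/|I|$.

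Put $W=\sum_{(J,\eta)\in\mathcal S_\nu}|J|$. For suitable unimodular numbers $c_{J,\eta}$, the function $F(y)=\sum_{\mathcal S_\nu}c_{J,\eta}\one_J(y)e(y\eta)$ satisfies $\langle h,F\rangle\ge\eps_\nu W$. Since $|\sum_{y\in I}e(y\alpha)|\le1/(2\|\alpha\|)$, the rules (i) and (ii) give
$$
\|F\|_2^2\le W+2\sum_{(J,\eta)\in\mathcal S_\nu}R_\nu\frac{|J|}{2R_\nu}=2W .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{packZ}
\sum_{(J,\eta)\in\mathcal S_\nu}|J|\le2\eps_\nu^{-2}\|h\|_2^2 .
\end{equation}
It follows that $|E_\nu|\le2\eps_\nu^3\|h\|_2^2$. So the set $E_\nu^*=\{M\one_{E_\nu}\ge\eps_\nu/4\}$ has $O(\eps_\nu^2\|h\|_2^2)$ points. In view of \eqref{param2}, we may discard all the sets $E_\nu^*$.

\subsection{The ranks of scales}

Fix $x\notin\bigcup_\nu E^*_\nu$ with $Mh(x)\le\lambda$, and fix $\xi$. We say that $(J,\eta)\in\mathcal S_\nu$ \emph{captures} the scale $s$ if
$$
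\eps_\nu2^s\le|J|,\qquad\dist(x,J)\le3|J|/\eps_\nu,\qquad\|\xi-\eta\|\le2R_\nu/(\eps_\nu2^s).
$$
In this case it also captures all smaller scales. The \emph{rank} of $s\in[0,S]$ is the least $\nu$ such that some pair from $\mathcal S_\nu$ captures $s$; it is infinite if there is no such $\nu$. The rank is a nondecreasing function of $s$.

Suppose that the rank of $s$ exceeds $\nu$. Then there is no $\nu$-large pair $(I,\xi')$ with
\begin{equation}\label{nolarge}
|I|\ge\eps_\nu2^s,\qquad\dist(x,I)\le2^{s+1}+|I|,\qquad\|\xi-\xi'\|\le2^{-s}.
\end{equation}
Indeed, such a pair has $\dist(x,I)\le3|I|/\eps_\nu$, so the inclusion $I\subset E_\nu$ would imply $x\in E_\nu^*$. Otherwise there is $(J,\eta)\in\mathcal S_\nu$ with $J\supset I$ and $\|\xi'-\eta\|\le R_\nu/|I|$, and this pair captures $s$.

Next we show that
\begin{equation}\label{onescale}
|A_s(x,\xi)|\lesssim\lambda_\nu\qquad\text{if the rank of $s$ is at least $\nu$}.
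\end{equation}
For $\nu=0$ this follows from $Mh(x)\le\lambda$. For $\nu\ge1$, let $\ell\ge1$ be the least power of $2$ with $\ell\ge\eps_{\nu-1}2^s$. Cover the support of $\psi_s(x-\cdot)$ by the dyadic intervals $I$ of length $\ell$ that meet it. By \eqref{nolarge}, none of the pairs $(I,\xi)$ is $(\nu-1)$-large. The oscillation of $\psi_s(x-\cdot)$ on each $I$ is at most $C(\ell-1)2^{-2s}\lesssim\eps_{\nu-1}2^{-s}$. These two facts give \eqref{onescale}. In particular, the scales of infinite rank contribute nothing.

Let $[a,b]$ be the interval of scales of rank $\nu$, assuming it is nonempty. Choose a pair $(J,\eta)\in\mathcal S_\nu$ that captures $b$. Put $b'=b-\lceil\log_2(2R_\nu/\eps_\nu^2)\rceil$, so that $b-b'\lesssim t_\nu$. For $s\le b'$ we have
\begin{equation}\label{close}
2^s\le|J|,\qquad2^s\|\xi-\eta\|\le\eps_\nu2^{s-b'} .
\end{equation}
For the scales $s>b'$ we use \eqref{onescale}. For the others we use the trivial bound $|A_s(x,\xi)-A_s(x,\eta)|\lesssim2^s\|\xi-\eta\|$. This yields
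\begin{equation}\label{freeze}
\Big|\sum_{s=a}^bA_s(x,\xi)\Big|\le Ct_\nu\lambda_\nu+\Big|\sum_{s=a}^{b'}\psi_s*g(x)\Big|,\qquad g(y)=h(y)e(-y\eta),
\end{equation}
where the last sum may be empty.

\subsection{An estimate for one selected frequency}

We now bound the last term of \eqref{freeze} by a function that depends only on $\nu$ and $(J,\eta)$. Define a family $\mathcal L$ of disjoint dyadic intervals and a number $\theta\le1$ as follows.

If $\nu=0$, let $\mathcal L$ consist of the maximal dyadic intervals on which the average of $|h|$ exceeds $2\lambda$, and put $\theta=1$.

If $\nu\ge1$, let $\mathcal L$ consist of the maximal dyadic intervals having a half $I'$ such that $(I',\eta)$ is $(\nu-1)$-large, and put $\theta=\lambda_\nu$.

Write $g=g_0+\sum_{I\in\mathcal L}g_I$, where $g_0$ is obtained by averaging $g$ over each $I\in\mathcal L$, and $g_I$ is supported in $I$ and has sum zero. In both cases
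$$
|g_0|\le4\lambda_\nu,\qquad\|g_I\|_1\le8\lambda_\nu|I|/\theta .
$$
For $\nu=0$ this is the usual Calder\'on--Zygmund decomposition. For $\nu\ge1$ the second bound follows from $|h|\le1$. The first holds because the pair $(I,\eta)$ is not $(\nu-1)$-large if $I\in\mathcal L$ or if $I$ is a single point outside $\bigcup\mathcal L$.

Moreover, if $a\le s\le b'$, $I\in\mathcal L$ and $\dist(x,I)\le2^{s+1}$, then
$$
|I|\le\theta\,2^{s+1}.
$$
For $\nu=0$ this is so because $Mh(x)\le\lambda$ forces $\dist(x,I)\ge|I|$. For $\nu\ge1$ we apply \eqref{nolarge} to the pair $(I',\eta)$, which is allowed by \eqref{close}, and get $|I'|<\eps_{\nu-1}2^s$.

Thus $\psi_s*g_I(x)$, for $a\le s\le b'$, vanishes unless $2^{s+1}\ge\max(\dist(x,I),|I|/\theta)$. In that case it is $O(2^{-2s}|I|\,\|g_I\|_1)$. By \eqref{close}, all the points and intervals involved lie in
$$
J^*=\{y:\dist(y,J)\le7|J|/\eps_\nu\}.
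$$
Summing over $s$, we obtain
$$
\Big|\sum_{s=a}^{b'}\psi_s*g(x)\Big|\le H^*(g_0\one_{J^*})(x)+C\lambda_\nu\Lambda(x)=:\Phi_{\nu,J,\eta}(x).
$$
Here $\Lambda$ is the function \eqref{marc} for the intervals $I\in\mathcal L$ contained in $J^*$, with $\ell_I=|I|/\theta$.

For $q\ge2$ we have $\|\Phi_{\nu,J,\eta}\|_q\lesssim q\lambda_\nu|J^*|^{1/q}$. Chebyshev's inequality with $q=5t_\nu$ shows that $\Phi_{\nu,J,\eta}\lesssim t_\nu\lambda_\nu$ outside a set of at most $\eps_\nu^5|J^*|\lesssim\eps_\nu^4|J|$ points. By \eqref{packZ}, the union of these sets over all $\nu$ and all $(J,\eta)\in\mathcal S_\nu$ has at most
$$
C\sum_\nu\eps_\nu^2\|h\|_2^2\lesssim e^{-t}\|h\|_2^2
$$
points. This union does not depend on $\xi$. If $x$ lies outside it, then \eqref{freeze} gives
$$
\Big|\sum_{s=0}^SA_s(x,\xi)\Big|\lesssim\sum_\nu t_\nu\lambda_\nu\lesssim t\lambda .
$$
This proves \eqref{onZ}. The proofs of Theorems \ref{thm_conv} and \ref{thm_dist} are now complete.

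\section{Divergent series}

Theorem~\ref{thm_div} rests on the following finite construction.

\begin{lemma}\label{lem_div}
Let $N$ be a sufficiently large integer (depending on $\{p_j\}$), let $R=5N^2$, and let $a\ge0$. Then there exist $b>a$, a function $f$ and a set $E$, both determined by the coordinates $x_a,\ldots,x_{b-1}$, such that
$$
0\le f\le R^R,\qquad\int f=1,\qquad|E|\ge c,
$$
and for each $x\in E$ there are $n,n'\in[m_a,m_b]$ with $|S_{n'}f(x)-S_nf(x)|\ge cN^{3/2}$.
\end{lemma}

The idea is as follows. We take $N$ unimodular functions, each of which has $N$ martingale differences of size $N^{-1/2}$. Their product would lose these differences, so we switch each function on only with probability about $1/N$. The high digits of $n$ then choose both the switches that suit the point $x$ and the differences that are to be added. These two choices require only $O(N^2)$ coordinates.

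\subsection{Coding of functions by high coordinates}

If $p_j\to\infty$, let $U$ be the unit circle, and call an index $j$ admissible if $p_j>R$. Otherwise some value $p$ occurs infinitely often in $\{p_j\}$. In this case let $U$ be the group of $p$-th roots of unity, call $j$ admissible if $p_j=p$, and assume that $R\ge p$. In both cases we fix $\zeta\in U$ with $|\zeta-1|\ge1$. Below we use only admissible indices $j\ge a$.

Put $\rho=1-1/R$. For $u\in U$ define a function of $x_j$ by
$$
\varphi_{j,u}=\sum_{|l|<R}\Big(1-\frac{|l|}R\Big)(ur_j)^l\qquad\text{or}\qquad\varphi_{j,u}=1-\rho+\rho\,p\,\one_{\{r_j=\bar u\}}
$$
in the first and the second case, respectively. Then
$$
0\le\varphi_{j,u}\le R,\qquad\int\varphi_{j,u}=1,\qquad\int\varphi_{j,u}\bar r_j=\rho u .
$$

Suppose that $u_1,\ldots,u_R$ are $\F_L$-measurable functions with values in $U$. Choose distinct admissible indices $j_1,\ldots,j_R\ge L$, take $b$ greater than all of them, and put
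\begin{equation}\label{def_f}
f(x)=\prod_{i=1}^R\varphi_{j_i,u_i(x)}(x_{j_i}).
\end{equation}
Then $0\le f\le R^R$ and $\int f=1$. For $Q\subset\{1,\ldots,R\}$ and $n=\sum_{i\in Q}m_{j_i}$ we have
\begin{equation}\label{coding}
\E_L(f\bar w_n)=\rho^{|Q|}\prod_{i\in Q}u_i,\qquad\rho^{|Q|}\ge\frac14 .
\end{equation}

\subsection{The choice of the functions $u_i$}

Take finite sets of admissible indices
$$
A_1<D_1<C_1<A_2<D_2<C_2<\ldots<A_N<D_N<C_N,
$$
where each set lies to the left of the next one, and let $L>\max C_N$. Each $D_k$ has $N$ elements. Each $A_k$ and each $C_k$ is so large that its coordinates generate atoms of measure at most $N^{-2}$.

Let $\gamma_k$ be a function of the coordinates from $A_k$ with values in $\{1,\ldots,4N\}$, which takes each value with probability at most $1/(2N)$. Put
$$
Y_k=N^{-1/2}\sum_{j\in D_k}\re r_j .
$$
Let $F_k$ be a function of the coordinates from $D_k\cup C_k$ with values in $\{1,\zeta\}$. We choose it so that, conditionally on the coordinates from $D_k$, it equals $\zeta$ with probability $\frac12(1+\sin Y_k)+O(N^{-2})$.

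Fix $j\in D_k$ and put $Y'=Y_k-N^{-1/2}\re r_j$, which does not depend on $x_j$. By Taylor's formula,
$$
\E_j(F_kr_j)=\frac{\zeta-1}{2\sqrt N}\Big(\int r_j\re r_j\Big)\E_j\cos Y'+O(N^{-1}).
$$
Here $\int r_j\re r_j\in\{1/2,1\}$ and $\int\cos Y'\ge1-\frac12\int|Y'|^2\ge\frac12$. Therefore the function
$$
V=\sum_{k=1}^N\sum_{j\in D_k}|\E_j(F_kr_j)|
$$
satisfies $V\le CN^{3/2}$ and $\int V\ge cN^{3/2}$. It follows that the measure of the set $E=\{V\ge\frac12\int V\}$ is bounded from below by an absolute constant.

As $u_1,\ldots,u_R$ we take the $N^2$ functions $r_j$, $j\in D=\bigcup_kD_k$, and the $4N^2$ functions
$$
u_{k,l}=F_k\one_{\{\gamma_k=l\}}+\one_{\{\gamma_k\ne l\}},\qquad1\le k\le N,\quad1\le l\le4N .
$$
They all take values in $U$, and $|\int u_{k,l}|\ge1-1/N$. We define $f$ by \eqref{def_f}.

\subsection{The proof of Lemma~\ref{lem_div}}

Fix $x\in E$. Put $l_k=\gamma_k(x)$ and $g=\prod_ku_{k,l_k}$. Let us compute $\E_j(gr_j)$ at $x$ for $j\in D_k$. The factors of $g$ with indices less than $k$ are unimodular constants on $I_j(x)$. The $k$-th factor equals $F_k$ there. The remaining factors are independent of each other and of all preceding coordinates. Hence
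$$
|\E_j(gr_j)(x)|\ge(1-1/N)^N|\E_j(F_kr_j)(x)|\ge\frac14|\E_j(F_kr_j)(x)| .
$$

Any finite family of complex numbers has a subfamily whose sum is, in modulus, at least a quarter of the sum of all the moduli. So there is $D'\subset D$ with
$$
\Big|\sum_{j\in D'}\bar r_j(x)\,\E_j(gr_j)(x)\Big|\ge\frac{V(x)}{16}\ge cN^{3/2}.
$$
Put $\alpha=\sum_{j\in D'}m_j<m_L$. The function $gw_\alpha$ is a product of distinct functions $u_i$. Let $Q$ be the set of their indices, and let $n$ be as in \eqref{coding}. By \eqref{shift} and \eqref{coding},
$$
S_{n+\alpha}f-S_nf=\rho^{|Q|}w_n\,S_\alpha(gw_\alpha).
$$
The interval $[0,\alpha)$ is the disjoint union of the intervals $[\alpha^{(j+1)},\alpha^{(j+1)}+m_j)$, $j\in D'$. Using \eqref{shift} once more, we get
$$
S_\alpha(gw_\alpha)=\sum_{j\in D'}w_{\alpha^{(j+1)}}\E_j\big(gw_\alpha\bar w_{\alpha^{(j+1)}}\big)=w_\alpha\sum_{j\in D'}\bar r_j\,\E_j(gr_j).
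$$
The lemma follows with $n'=n+\alpha$.

\subsection{The proof of Theorem~\ref{thm_div}}

By assumption, $\Psi(R^R)=o(N^{3/2})$ for $R=5N^2$ as $N\to\infty$. Choose $N_k$, $k\ge1$, so large that the numbers $R_k=5N_k^2$ and $c_k=kN_k^{-3/2}$ satisfy
$$
2^kc_k\le1,\qquad2^kc_k\Psi(R_k^{R_k})\le2^{-k}.
$$
Apply Lemma~\ref{lem_div} with $N=N_k$ on successive disjoint ranges of coordinates $[a_k,b_k)$. We obtain functions $f_k$ and sets $E_k$. Put $f=\sum_kc_kf_k\in L^1$.

Since $f\le\sup_k2^kc_kf_k$ and $\sum2^{-k}=1$, at each point where $f$ is finite there is a $k$ with $f\le2^kc_kf_k$. (Otherwise summing the strict inequalities $c_kf_k<2^{-k}f$ would give $f<f$.) The function $y\Psi(y)$ is nondecreasing, and therefore
$$
\int f\,\Psi(f)\le\sum_k2^kc_k\Psi(R_k^{R_k})\int f_k<\infty .
$$

The spectrum of $f_k$ lies in $\{0\}\cup[m_{a_k},m_{b_k})$. So for $n,n'\in[m_{a_k},m_{b_k}]$ we have $S_{n'}f-S_nf=c_k(S_{n'}f_k-S_nf_k)$. Hence $2S^*f\ge ck$ on $E_k$. The sets $E_k$ are independent and their measures are bounded from below. By the Borel--Cantelli lemma, almost every point belongs to infinitely many of them, and so $S^*f=\infty$ almost everywhere.

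\begin{thebibliography}{99}

\bibitem{Ant} N. Yu. Antonov, \emph{Convergence of Fourier series}, East J. Approx., \textbf{2}:2, 187--196 (1996)

\bibitem{Bil} P. Billard, \emph{Sur la convergence presque partout des s\'eries de Fourier--Walsh des fonctions de l'espace $L^2(0,1)$}, Studia Math., \textbf{28}, 363--388 (1967)

\bibitem{Boch} S. V. Bochkarev, \emph{Everywhere divergent Fourier series with respect to the Walsh system and with respect to multiplicative systems}, Russian Math. Surveys, \textbf{59}:1, 103--124 (2004)

\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math., \textbf{116}, 135--157 (1966)

\bibitem{DP} F. Di Plinio, \emph{Carleson's theorem in every UMD space}, arXiv:2612.09966 (2026)

\bibitem{Fef} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. (2), \textbf{98}, 551--571 (1973)

\bibitem{Gab} M. R. Gabdullin, \emph{Further results on everywhere divergent Fourier series}, arXiv:2612.06220 (2026)

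\bibitem{Gat} G. G\'at, \emph{On almost everywhere convergence of Fourier series on unbounded Vilenkin groups}, Publ. Math. Debrecen, \textbf{75}, 85--94 (2009)

\bibitem{Gos} J. Gosselin, \emph{Almost everywhere convergence of Vilenkin--Fourier series}, Trans. Amer. Math. Soc., \textbf{185}, 345--370 (1973)

\bibitem{Hunt} R. A. Hunt, \emph{On the convergence of Fourier series}, in: Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 235--255 (1968)

\bibitem{Hunt2} R. A. Hunt, \emph{An estimate of the conjugate function}, Studia Math., \textbf{44}, 371--377 (1972)

\bibitem{Kon} S. V. Konyagin, \emph{On everywhere divergence of trigonometric Fourier series}, Sb. Math., \textbf{191}:1, 97--120 (2000)

\bibitem{LT} M. Lacey, C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett., \textbf{7}, 361--370 (2000)

\bibitem{OAI} OpenAI, \emph{Almost-everywhere Fourier convergence in $L\log L$}, preprint, \texttt{github.com/openai/math} (2026)

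\bibitem{Sj} P. Sj\"olin, \emph{An inequality of Paley and convergence a.e. of Walsh--Fourier series}, Ark. Mat., \textbf{7}, 551--570 (1969)

\bibitem{SS} P. Sj\"olin, F. Soria, \emph{Remarks on a theorem by N. Yu. Antonov}, Studia Math., \textbf{158}:1, 79--97 (2003)

\bibitem{Thiele} C. Thiele, \emph{The quartile operator and pointwise convergence of Walsh series}, Trans. Amer. Math. Soc., \textbf{352}, 5745--5766 (2000)

\bibitem{Tsel} A. Tselishchev, \emph{Littlewood--Paley--Rubio de Francia inequality for unbounded Vilenkin systems}, arXiv preprint (2022)

\bibitem{Young1} Wo-Sang Young, \emph{Mean convergence of generalized Walsh--Fourier series}, Trans. Amer. Math. Soc., \textbf{218}, 311--320 (1976)

\end{thebibliography}
\end{document}
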